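\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\nn}{\mathfrak n}
\newcommand{\X}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\evol}{evol}
\begin{document}

\begin{center}
{\bf\Large On Lie's third theorem for tame Lie algebras\\[1mm]
and the smooth structure of Kac--Moody groups}
\end{center}
\begin{center}
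Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\sc Abstract.} We prove that a tame Fr\'echet Lie algebra belongs to a tame
local Lie group if and only if its adjoint equation is tamely solvable. The
chart is obtained by integrating an element along its family of
regularizations, and it is controlled by Colombeau-type estimates. As a
consequence, the unitary form of every symmetrizable Kac--Moody group is a dense
subgroup of a regular Fr\'echet--Lie group whose Lie algebra is the smooth
completion of the compact form. An application to Lie algebras of vector fields
is given.
}

\section{Introduction}\label{intro}

Lie's third theorem assigns a Lie group to every finite-dimensional real Lie
algebra. In infinite dimensions it meets three well-known obstacles:
\begin{itemize}
\item[(i)] A Banach--Lie algebra has a local group, given by the
Campbell--Hausdorff series, but it need not have a global one (\cite{EK}).
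\item[(ii)] The complex vector fields on a compact manifold of positive dimension
belong to no Lie group with an exponential function (\cite{Lem}).
\item[(iii)] The real vector fields do belong to a Lie group. This group cannot
be found in exponential coordinates, however, since its exponential function is
not a local diffeomorphism (\cite{Mil}).
\end{itemize}
To decide which locally convex Lie algebras have a local or a global group is one
of the fundamental problems of the subject, listed as (FP3) in Neeb's survey
\cite{Neeb}. There are existence theorems for algebras on which exponential
coordinates work, for limits of finite-dimensional algebras, for extensions, and
for certain subalgebras of the Lie algebra of a given group (see \cite{Gl},
\cite{GN}, \cite{Neeb}, \cite{Om}, \cite{Rob}). We know of none which applies to
an abstractly given algebra whose bracket loses derivatives in the way the
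bracket of vector fields does.

The most prominent algebras of this kind are the Kac--Moody algebras. In the
affine case their completions belong to extensions of loop groups (\cite{GW},
\cite{PS}), and charts are supplied by the finite-dimensional target of the
loops. In the indefinite case no such model is known. Kac and Peterson studied
the unitary form $K$ as an abstract and topological group (\cite{KP2}). For
symmetrizable Cartan matrices they proved positivity of the contravariant form,
together with norm bounds for the action of the algebra (\cite{KP1}). Suto
exponentiated elements of Sobolev-type completions of the compact form $\kk$ to
unitary operators (\cite{Su}). Another analytic approach is due to
Rodriguez-Carrington (\cite{Rod}), and Leslie obtained diffeological groups
(\cite{Les}). These works provide groups but no charts. To our knowledge, it has
remained open for every Cartan matrix of indefinite type whether a completion of
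$\kk$ is the Lie algebra of a Lie group.

We answer this question affirmatively for all symmetrizable Cartan matrices, by
solving the local integration problem in Hamilton's tame category. There are
three main results. First, a tame Lie algebra has a tame local Lie group if and
only if the linear equation $\dot u+[\xi,u]=f$ is uniquely solvable with tame
estimates (Theorems \ref{local} and \ref{converse}). Second, there is a global
group as soon as a suitable module contains a separating vector (Theorem
\ref{global}). This group is regular in Milnor's sense, a property which does not
follow from completeness of the model space (\cite{HS}). Third, $K$ is a dense
subgroup of a regular Fr\'echet--Lie group whose Lie algebra consists of the
rapidly decreasing series in $\kk$ (Theorem \ref{KM}).

The method has a parallel in nonlinear generalized functions. In constructing a
diffeomorphism invariant version of Colombeau's algebra \cite{Col}, Farkas,
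Grosser, Kunzinger and Steinbauer \cite{FGKS} face the fact that smoothing does
not commute with the acting group. They keep the whole family of regularizations
of an object and test it by powers of the smoothing parameter. Only the resulting
classes, the moderate and the negligible families, have to be preserved by the
group, and the second class is an ideal in the first. We use none of their
theorems, but we apply their terminology to the adjoint action. The regularizations of
$x$ form a curve from $0$ to $x$, and we read the smoothing parameter as time.
The velocity of this curve is negligible, so its bracket with any moderate family
is negligible too. It follows that the Maurer--Cartan form of the group to be
constructed differs from the identity by a small \emph{smoothing} operator. This
removes obstacle (iii).

The other ingredients are classical. The passage from a Maurer--Cartan form to a
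local group goes back to F.~Schur and \'E.~Cartan, and paths in the Lie algebra
are used as in \cite{DK}. Our chart is an infinite product of exponentials, hence
a relative of canonical coordinates of the second kind (cf.\ \cite{Rob}), and its
error term resembles a paraproduct (\cite{Bony}). Energy estimates have been used
to integrate representations of groups already known to exist, for instance in
\cite{TL}.

Section \ref{notation} fixes the notation and section \ref{scheme} outlines the
construction. Section \ref{calc} collects what we need from tame calculus.
Section \ref{adm} introduces the solvability condition and a criterion for it.
The local group is built in section \ref{constr} and the global one in section
\ref{glob}. Sections \ref{kacmoody} and \ref{fields} contain the applications to
Kac--Moody algebras and to vector fields.

\section{Notation and Terminology}\label{notation}

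Vector spaces are real unless stated otherwise, $I=[0,1]$, and a dot denotes
$d/dt$. The letters $C,C_n,\dots$ stand for constants which may change from line
to line. A \emph{graded space} is a Fr\'echet space $E$ with a defining sequence
of seminorms $|\cdot|_0\le|\cdot|_1\le\dots$. We put $PE=C(I,E)$, graded by
$|u|_n=\sup_t|u(t)|_n$, and $P^1E=C^1(I,E)$, graded by $|u|_n+|\dot u|_n$.

Smooth maps and Lie groups are understood as in \cite{Ham}, \cite{Mil}. For a
$C^1$ curve $\gamma$ in a Lie group $G$ with Lie algebra $\g$ we write
$\delta\gamma=\gamma^{-1}\dot\gamma$. The curve is determined by $\gamma(0)$ and
$\delta\gamma$. The group is \emph{regular} if every smooth $\xi:I\to\g$ equals
$\delta\gamma$ for some $\gamma$ with $\gamma(0)=1$, and
$\evol(\xi):=\gamma(1)$ depends smoothly on $\xi$.

A \emph{local Lie group} on $E$ consists of smooth maps $(x,y)\mapsto xy$ and
$x\mapsto x^{-1}$, defined near the origin, which satisfy the group axioms near
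the origin with $0$ as the unit. Its Lie algebra is $E$ with the bracket of left
invariant vector fields.

\section{Scheme of construction}\label{scheme}

The construction proceeds through the following definitions {\bf(Di)} and
theorems {\bf(Tj)}.
\begin{itemize}
\item[\bf(D1)] Admissible Lie algebras $\g$ and admissible modules.
\item[\bf(D2)] Smoothing operators $S_t$ on $\g$, running from $S_0=0$ to
$S_1=\id$.
\item[\bf(T1)] $Sv$ is moderate, while $\dot Sx$ and $[\dot Sx,Sv]$ are
negligible.
\item[\bf(D3)] $\om_x(v):=\eta(1)$, where $\dot\eta+[\dot Sx,\eta]=\dot Sv$ and
$\eta(0)=0$.
\item[\bf(T2)] $\om$ satisfies the Maurer--Cartan equation.
\item[\bf(T3)] $\om_x$ is invertible for all $x$ near $0$.
\item[\bf(T4)] The equation $\om_\gamma(\dot\gamma)=\xi$ is solvable for small
data.
\item[\bf(D4)] The product $xy$.
\item[\bf(T5)] This product defines a local Lie group with Lie algebra $\g$.
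\item[\bf(T6)] Admissible modules integrate to local representations.
\item[\bf(T7)] A module with a separating vector yields a global regular group.
\end{itemize}

{\bf ad (D3):} If a regular group with Lie algebra $\g$ were given, $\om$ would
be the pullback of its Maurer--Cartan form under $x\mapsto\evol(\dot Sx)$. The
definition itself refers only to $\g$.

{\bf ad (T2), (T3):} {\bf(T2)} holds for any family $S_t$, and smoothing enters
only in {\bf(T3)}. The classical choice $S_t=t\id$ gives exponential coordinates
and $\om_x=\int_0^1e^{-s\ad x}\,ds$. For the field
$x=(2\pi/k)\partial_\theta$ on the circle, this operator annihilates the $k$-th
Fourier mode, so {\bf(T3)} fails. With {\bf(D2)}, a mode of $v$ is switched on
only when all of $x$ has already acted, except for a tail of comparable or higher
frequency.

{\bf ad (T7):} Banach--Lie algebras are admissible. By obstacle (i), the last
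step therefore requires an additional hypothesis.

\section{Calculus}\label{calc}

Our reference is \cite{Ham}, Part II. A map $F$ from an open subset of a graded
space to a graded space is \emph{tame} if it is continuous and if, near each
point, $|F(x)|_n\le C_n(1+|x|_{n+r})$ for some $r$ and all $n$. For linear maps
this amounts to $|Fx|_n\le C_n|x|_{n+r}$. A smooth map is \emph{smooth tame} if
it and all its derivatives $D^kF(x)(h_1,\dots,h_k)$ are tame. Compositions of
such maps are smooth tame. A local Lie group is called tame if its operations are
smooth tame.

For a Banach space $B$, let $\Sigma(B)$ be the space of sequences
$(b_j)_{j\ge0}$ in $B$ for which all the norms $\sum_je^{nj}\|b_j\|$ are finite.
A graded space $E$ is a \emph{tame space} if there are tame linear maps
$L:E\to\Sigma(B)$ and $M:\Sigma(B)\to E$ with $ML=\id$. Finite products of tame
spaces are tame. If $E$ is tame, so are $PE$ and $P^1E$, because
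$C^i(I,\Sigma(B))$ and $\Sigma(C^i(I,B))$ agree up to a shift of the grading by
one.

If $F$ is smooth tame, so is $\gamma\mapsto F\circ\gamma$, both on continuous and
on $C^1$ curves. Its derivatives are computed pointwise, and the estimates follow
by covering the image of a curve with finitely many neighborhoods on which the
estimates for $F$ and its derivatives hold.

\begin{thm}[Nash--Moser; \cite{Ham}, III.1.1.1]\label{NM}
Let $\Theta$ be a smooth tame map from an open subset of a tame space to a tame
space. Suppose that every $D\Theta(x)$ is bijective and that
$(x,k)\mapsto D\Theta(x)^{-1}k$ is smooth tame. Then $\Theta$ is locally
invertible, with smooth tame local inverses.
\end{thm}

\begin{lem}\label{inverse}
Let $(x,h)\mapsto T(x)h$ be a smooth tame family of linear bijections between
graded spaces. Suppose that locally in $x$, for some $r$ and all $n$,
\[
|T(x)^{-1}k|_n\le C_n\big(|k|_{n+r}+|x|_{n+r}|k|_r\big).
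\]
Then $(x,k)\mapsto T(x)^{-1}k$ is smooth tame.
\end{lem}

\begin{proof}
The family of inverses is continuous, by the estimate and the identity
\[
T(x)^{-1}k-T(x_0)^{-1}k_0=T(x)^{-1}\big(k-T(x)T(x_0)^{-1}k_0\big).
\]
Hence it is tame. By \cite{Ham}, II.3.1.1, a tame family of inverses of a smooth
tame family is smooth tame.
\end{proof}

\begin{lem}\label{blocks}
On a tame space $E$ there are linear operators $\Delta_j$, $j\in\N_0$, with
$\sum_j\Delta_jx=x$, such that for every sufficiently large $r$ and all
$m,n\in\N_0$
\begin{align}
|\Delta_jx|_m&\le C_{m,n}\,e^{j(m+r-n)}|x|_{n+r},\label{block}\\
|x|_m^2&\le C_m\,|x|_r\,|x|_{2m+3r+2}.\label{interp}
\end{align}
\end{lem}

\begin{proof}
Let $\Delta_jx$ be the image under $M$ of the sequence obtained from $Lx$ by
replacing all entries but the $j$-th by zero. Then
$|\Delta_jx|_m\le C_me^{j(m+r)}\|(Lx)_j\|$ and
$\|(Lx)_j\|\le C_ne^{-jn}|x|_{n+r}$, which gives (\ref{block}). Multiplying the
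cases $n=0$ and $n=2m+2r+2$ yields
$|\Delta_jx|_m^2\le C_me^{-2j}|x|_r|x|_{2m+3r+2}$. Now take square roots and sum
over $j$.
\end{proof}

\section{Admissible modules}\label{adm}

\begin{dfn}\label{defadm}{\bf(D1)}
Let $\g$ be a Lie algebra whose underlying space is tame. A \emph{tame module} is
a graded space $V$ with a representation of $\g$ such that, for some $r$ and all
$n$,
\begin{equation}\label{tame}
|x\cdot v|_n\le C_n\big(|x|_{n+r}|v|_r+|x|_r|v|_{n+r}\big).
\end{equation}
It is \emph{admissible} if there are $r$ and $c>0$ with the following property.
For all $\xi\in P\g$ with $|\xi|_r<c$, all $v\in V$ and all $f\in PV$, the problem
\begin{equation}\label{cauchy}
\dot u+\xi\cdot u=f,\qquad u(0)=v
\end{equation}
has exactly one solution $u\in P^1V$, and for all $n$
\begin{equation}\label{est}
\sup_t|u(t)|_n\le
C_n\big(|v|_{n+r}+|f|_{n+r}+|\xi|_{n+r}(|v|_r+|f|_r)\big).
\end{equation}
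The Lie algebra $\g$ is called \emph{tame}, resp.\ \emph{admissible}, if its
adjoint module is.
\end{dfn}

These conditions persist when $r$ is increased. By (\ref{tame}) and
(\ref{cauchy}), $\dot u$ satisfies an estimate like (\ref{est}), locally in $\xi$
and with $2r$ in place of $r$. So Lemma \ref{inverse} applies to
$T(\xi)u=(u(0),\dot u+\xi\cdot u)$. Thus \emph{in an admissible module the
solution $u\in P^1V$ is a smooth tame function of $(\xi,v,f)$.}

By a \emph{Hilbert scale} we mean a space $V=\bigcap_n\operatorname{dom}Q^n$,
where $Q\ge1$ is self-adjoint on a Hilbert space $H$, graded by the inner
products $\la u,v\ra_n=\la Q^nu,Q^nv\ra$. It is a tame space: if $E_j$ is the
spectral projection for $[e^j,e^{j+1})$, take $Lv=(E_jv)_j\in\Sigma(H)$ and
$M(b_j)_j=\sum_jE_jb_j$.

\begin{prop}\label{energy}
Let the tame module $V$ be a Hilbert scale, and suppose that for some $r$ and all
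$n$
\begin{equation}\label{en}
|\la x\cdot v,v\ra_n|\le C_n\big(|x|_r|v|_n+|x|_{n+r}|v|_0\big)|v|_n .
\end{equation}
Then $V$ is admissible.
\end{prop}

\begin{proof}
Let $|\xi|_r<1$. Any solution of (\ref{cauchy}) satisfies
\[
\tfrac12\tfrac d{dt}|u(t)|_n^2\le
\big(C_n|u(t)|_n+C_n|\xi|_{n+r}|u(t)|_0+|f|_n\big)|u(t)|_n .
\]
Gronwall's inequality, applied first for $n=0$ and then for general $n$, gives
\begin{equation}\label{gron}
\sup_t|u(t)|_n\le C_n\big(|v|_n+|f|_n+|\xi|_{n+r}(|v|_0+|f|_0)\big).
\end{equation}
This proves uniqueness and (\ref{est}).

For existence, let $\Pi_k$ be the spectral projection for $[1,k]$. All the norms
are equivalent on $\Pi_kH\subseteq V$. Hence
$\dot u_k=\Pi_k(f-\xi\cdot u_k)$, $u_k(0)=\Pi_kv$, is a linear equation in
$\Pi_kH$ with bounded, norm-continuous coefficients, and it has a solution on
$I$. Since $\Pi_k$ is orthogonal for every $\la\,,\ra_n$, the same differential
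inequality holds for $u_k$. So $(u_k)$ and $(\xi\cdot u_k)$ are bounded in $PV$.
Now $u_k$ solves (\ref{cauchy}) with the data $\Pi_kv$ and
$f+(1-\Pi_k)(\xi\cdot u_k-f)$. These converge to $v$ and $f$, because
$|(1-\Pi_k)w|_n\le k^{-1}|w|_{n+1}$. By (\ref{gron}), applied to differences,
$(u_k)$ converges in $PV$. By the equation it converges in $P^1V$, and the limit
solves (\ref{cauchy}).
\end{proof}

\section{Construction of the local group}\label{constr}

In the first three subsections, $\g$ is an admissible Lie algebra. We fix
$r\ge1$ such that (\ref{block}), (\ref{interp}), (\ref{tame}) and (\ref{est})
hold for $E=V=\g$.

\subsection{Moderate and negligible curves}

Put $\eps=1-t$. A curve $u:[0,1)\to\g$ is \emph{moderate} if each $|u(t)|_m$ is
$O(\eps^{-q})$ for some $q$. It is \emph{negligible} if each $|u(t)|_m$ is
$O(\eps^q)$ for every $q$.

\begin{dfn}{\bf(D2)}
Let $t_j=1-e^{-j}$. Choose smooth non-decreasing functions $\theta_j$ with
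$\theta_j=0$ for $t\le t_j$, $\theta_j=1$ for $t\ge t_{j+1}$, and
$\dot\theta_j\le Ce^j$. Set
\[
S_tx:=\sum_{j\ge0}\theta_j(t)\Delta_jx\qquad(t\in I,\ x\in\g).
\]
\end{dfn}

\begin{prop}\label{modneg}{\bf(T1)}
For all $m,q\in\N_0$ and $t<1$,
\begin{align}
|S_tv|_m&\le C_m\,\eps^{-m-r}|v|_r,\label{mod}\\
|\dot S_tx|_m&\le C_{m,q}\,\eps^q|x|_{m+q+2r+1},\label{neg}\\
\big|[\dot S_tx,S_tv]\big|_m&\le C_{m,q}\,\eps^q|x|_{m+q+5r+1}|v|_r.\label{ideal}
\end{align}
In particular, $S:\g\to P^1\g$ is a tame linear map with $S_0=0$ and $S_1=\id$.
\end{prop}

\begin{proof}
Let $t_j\le t\le t_{j+1}$, so that $e^{-j-1}\le\eps\le e^{-j}$. Only
$\Delta_0v,\dots,\Delta_jv$ contribute to $S_tv$, and (\ref{block}) with $n=0$
gives (\ref{mod}). Next, $\dot S_tx=\dot\theta_j(t)\Delta_jx$, and (\ref{block})
with $n=m+q+r+1$ gives (\ref{neg}). By (\ref{tame}) and (\ref{mod}), the left
hand side of (\ref{ideal}) is at most
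\[
C_m\big(\eps^{-2r}|\dot S_tx|_{m+r}+\eps^{-m-2r}|\dot S_tx|_r\big)|v|_r .
\]
Apply (\ref{neg}) to the two terms with $q+2r$, resp.\ $q+m+2r$, in place of $q$.
Finally, $S_tx\to x$ and $\dot S_tx\to0$ as $t\to1$, so $Sx$ is $C^1$ on $I$.
Tameness follows from (\ref{neg}) with $q=0$.
\end{proof}

The essential feature of (\ref{ideal}) is that only one fixed seminorm of $v$
occurs, however large $m$ is.

\subsection{The Maurer--Cartan form}

\begin{dfn}{\bf(D3)}
For $x$ near $0$ and $v\in\g$, let $\eta=\eta_x(v)\in P^1\g$ be the solution of
\begin{equation}\label{eta}
\dot\eta+[\dot Sx,\eta]=\dot Sv,\qquad\eta(0)=0,
\end{equation}
and set $\om_x(v):=\eta_x(v)(1)$.
\end{dfn}

Both $\eta$ and $\om$ are smooth tame in $(x,v)$ and linear in $v$, and
$\om_0=\id$. We write $D_v$ for the derivative with respect to $x$ in the
direction $v$.

\begin{prop}{\bf(T2)}
For $x$ near $0$ and all $v,w\in\g$,
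\begin{equation}\label{MC}
D_v\om_x(w)-D_w\om_x(v)+[\om_x(v),\om_x(w)]=0 .
\end{equation}
\end{prop}

\begin{proof}
We omit the subscript $x$ and put $\xi=\dot Sx$. Differentiating (\ref{eta}) with
respect to $x$, resp.\ using the Jacobi identity, we get
\begin{align*}
\tfrac d{dt}D_v\eta(w)&=-[\dot Sv,\eta(w)]-[\xi,D_v\eta(w)],\\
\tfrac d{dt}[\eta(v),\eta(w)]&=[\dot Sv,\eta(w)]-[\dot Sw,\eta(v)]
-[\xi,[\eta(v),\eta(w)]].
\end{align*}
Hence $F=D_v\eta(w)-D_w\eta(v)+[\eta(v),\eta(w)]$ satisfies $\dot F+[\xi,F]=0$
and $F(0)=0$. By uniqueness, $F=0$. Evaluate at $t=1$.
\end{proof}

\begin{thm}\label{invertible}{\bf(T3)}
Put $a=6r+1$ and $R_x=\om_x-\id$. There is an open convex neighborhood $U$ of $0$
such that
\begin{equation}\label{smoothing}
|R_xv|_n\le C_n|x|_{n+a}|v|_r\qquad(x\in U,\ v\in\g,\ n\in\N_0),
\end{equation}
each $\om_x$ with $x\in U$ is bijective, and $(x,w)\mapsto\om_x^{-1}(w)$ is
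smooth tame.
\end{thm}

\begin{proof}
The curve $u=\eta_x(v)-Sv$ has $u(0)=0$ and $u(1)=R_xv$. By (\ref{eta}),
\[
\dot u+[\dot Sx,u]=f,\qquad f:=-[\dot Sx,Sv].
\]
Proposition \ref{modneg} gives $|f|_{n+r}\le C_n|x|_{n+a}|v|_r$ and
$|\dot Sx|_{n+r}\le C_n|x|_{n+a}$. If $|x|_a$ is small, (\ref{est}) applies and
yields
\[
|R_xv|_n\le C_n|x|_{n+a}(1+|x|_a)|v|_r .
\]
This proves (\ref{smoothing}).

Let $U$ be a ball for $|\cdot|_{r+a}$ so small that, in addition,
$|R_xv|_r\le\frac12|v|_r$ for $x\in U$. Then for $k\ge1$
\[
|R_x^kw|_n\le C_n2^{1-k}|x|_{n+a}|w|_r .
\]
So $\sum_{k\ge0}(-R_x)^kw$ converges in $\g$ and defines a two-sided inverse of
$\om_x$, with $|\om_x^{-1}(w)|_n\le|w|_n+C_n|x|_{n+a}|w|_r$. Lemma \ref{inverse}
completes the proof.
\end{proof}

\subsection{The group law}

For $\gamma\in P^1\g$ with values in $U$, put
\[
\delta\gamma:=\om_\gamma(\dot\gamma)\in P\g,\qquad
\Theta(\gamma):=(\gamma(0),\delta\gamma).
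\]

\begin{thm}\label{develop}{\bf(T4)}
For $h\in P^1\g$ and $u=\om_\gamma(h)$ we have
\begin{equation}\label{variation}
D\delta(\gamma)h=\dot u+[\delta\gamma,u].
\end{equation}
The map $\Theta$ restricts to a diffeomorphism between open neighborhoods of $0$
in $P^1\g$ and in $\g\times P\g$. Its inverse $\Gamma$ is smooth tame.
\end{thm}

\begin{proof}
$\Theta$ is smooth tame, and
\[
D\delta(\gamma)h=D_h\om_\gamma(\dot\gamma)+\om_\gamma(\dot h),\qquad
\dot u=D_{\dot\gamma}\om_\gamma(h)+\om_\gamma(\dot h).
\]
Subtracting and using (\ref{MC}) gives (\ref{variation}). Hence
$D\Theta(\gamma)h=(k,f)$ is equivalent to
\[
\dot u+[\delta\gamma,u]=f,\qquad u(0)=\om_{\gamma(0)}(k),\qquad
h=\om_\gamma^{-1}(u).
\]
For $\gamma$ near $0$, admissibility and Theorem \ref{invertible} show that there
is exactly one solution $h\in P^1\g$, and that it is a smooth tame function of
$(\gamma,k,f)$. Since $\Theta(0)=0$, Theorem \ref{NM} gives the claim.
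\end{proof}

In particular we have the following uniqueness principle.
\begin{itemize}
\item[(U)] Two curves near $0$ in $P^1\g$ coincide if they have the same initial
point and the same image under $\delta$.
\end{itemize}
From now on $x,y,z$ range over a sufficiently small neighborhood of $0$. The
curves to which we apply (U) depend continuously on these points, as elements of
$P^1\g$, and they vanish for $x=y=z=0$. Hence they are near $0$.

\begin{dfn}{\bf(D4)}
Let $\xi_y(t):=\om_{ty}(y)$, the image under $\delta$ of the segment
$t\mapsto ty$, and let $\check\xi_y(t):=-\xi_y(1-t)$. Set
\[
xy:=\Gamma(x,\xi_y)(1),\qquad y^{-1}:=\Gamma(0,\check\xi_y)(1).
\]
\end{dfn}

\begin{thm}\label{local}{\bf(T5)}
Every admissible Lie algebra $\g$ is the Lie algebra of a tame local Lie group,
namely the one defined by {\bf(D4)}. Its left Maurer--Cartan form is $\om$, and
\begin{equation}\label{chart}
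\Gamma(0,\dot Sx)(1)=x\qquad\text{for $x$ near $0$.}
\end{equation}
\end{thm}

\begin{proof}
Both operations are smooth tame. By (U), $\Gamma(x,0)$ is constant and
$\Gamma(0,\xi_y)$ is the segment from $0$ to $y$. So $x0=x$ and $0y=y$.

\emph{Left invariance.} Let $\gamma=\Gamma(x,\xi_y)$, and let $h$ and $f$ be the
derivatives of $\gamma$ and $\xi_y$ with respect to $y$ in a direction $w$. By
(\ref{variation}), $u=\om_\gamma(h)$ solves $\dot u+[\xi_y,u]=f$, $u(0)=0$. This
problem does not involve $x$. So $u(1)=\om_{xy}(h(1))$ equals its value for
$x=0$, which is $\om_y(w)$. Thus the left translation $y\mapsto xy$ preserves
$\om$, and therefore it preserves $\delta$.

\emph{Associativity.} The curves $t\mapsto x(y(tz))$ and $t\mapsto(xy)(tz)$ start
at $xy$, and $\delta$ maps both to $\xi_z$. By (U) they have the same endpoint.

\emph{Inverses.} Let $\gamma=\Gamma(0,\check\xi_y)$. The curves
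$t\mapsto y\gamma(t)$ and $t\mapsto(1-t)y$ start at $y$, and $\delta$ maps both
to $\check\xi_y$. Hence $yy^{-1}=0$. Associativity now gives
$y=y(y^{-1}(y^{-1})^{-1})=(y^{-1})^{-1}$, so $y^{-1}y=0$ as well.

\emph{The Lie algebra.} Since $\om$ is left invariant and $\om_0=\id$, it is the
Maurer--Cartan form. The left invariant fields are $X_v(x)=\om_x^{-1}(v)$. By
(\ref{MC}), $\om([X_v,X_w])=-d\om(X_v,X_w)=[v,w]$.

Finally, let $F(x)=\Gamma(0,\dot Sx)(1)$. Differentiate
$\delta\Gamma(0,\dot Sx)=\dot Sx$ in the direction $v$. By (\ref{variation}), the
corresponding curve $u$ solves (\ref{eta}). Hence $F^*\om=\om$. As $F(0)=0$, the
curves $t\mapsto F(tx)$ and $t\mapsto tx$ coincide by (U), which proves
(\ref{chart}).
\end{proof}

\subsection{Necessity of the hypothesis}

\begin{thm}\label{converse}
If a tame Lie algebra $\g$ is the Lie algebra of a tame local Lie group on $\g$,
then $\g$ is admissible.
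\end{thm}

\begin{proof}
Let $\om$ now be the left Maurer--Cartan form of the given local group. It
satisfies (\ref{MC}). The maps $\om$, $\om^{-1}$ and $\Ad$ are derivatives of
compositions of the group operations, so they are smooth tame. For $\gamma$ near
$0$ we have the usual identity
\[
\tfrac d{dt}\big(\Ad(\gamma)u\big)=\Ad(\gamma)\big(\dot u+[\delta\gamma,u]\big).
\]
So (\ref{cauchy}) with $\xi=\delta\gamma$ has the unique solution
\[
u(t)=\Ad(\gamma(t)^{-1})\Big(\Ad(\gamma(0))v+\int_0^t\Ad(\gamma(s))f(s)\,ds\Big),
\]
which is smooth tame in $(\gamma,v,f)$. This is all that the proof of Theorem
\ref{develop} required of admissibility. Consequently every small $\xi$ equals
$\delta\gamma$ with $\gamma=\Gamma(0,\xi)$, and $u$ is a tame function of
$(\xi,v,f)$. For suitable $r$ and $c$ this means that
\[
\sup_t|u(t)|_n\le C_n\big(1+|\xi|_{n+r}+|v|_{n+r}+|f|_{n+r}\big)
\]
whenever $|\xi|_r<c$ and $|v|_r+|f|_r<c$. Since $u$ is linear in $(v,f)$,
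rescaling $(v,f)$ gives (\ref{est}).
\end{proof}

\section{Globalization}\label{glob}

Let $\g$ be admissible, with the local group of Theorem \ref{local}.

\begin{prop}\label{rep}{\bf(T6)}
For every admissible module $V$ there are operators $\pi(x)\in GL(V)$, defined
for $x$ near $0$, such that $\pi(xy)=\pi(x)\pi(y)$. The map
$(x,v)\mapsto\pi(x)v$ is smooth, and its derivative with respect to $x$ at $0$ is
the given action of $\g$.
\end{prop}

\begin{proof}
Let $u$ solve $\dot u+\dot Sx\cdot u=0$, $u(0)=v$, and put $\tau(x)v=u(1)$. This
is smooth in $(x,v)$, and $\tau(0)=\id$. Both $p=D_wu$ and
$p=-\eta_x(w)\cdot u$ solve
\[
\dot p+\dot Sx\cdot p=-\dot Sw\cdot u,\qquad p(0)=0.
\]
For the first this follows by differentiating the equation for $u$, and for the
second from (\ref{eta}) and the module identity. Hence
\begin{equation}\label{dtau}
D_w\tau(x)v=-\om_x(w)\cdot\tau(x)v .
\end{equation}
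Therefore $t\mapsto\tau(x(ty))v$ and $t\mapsto\tau(ty)\tau(x)v$ both solve
$\dot u+\xi_y\cdot u=0$ with initial value $\tau(x)v$. So
$\tau(xy)=\tau(y)\tau(x)$, and $\pi(x):=\tau(x^{-1})=\tau(x)^{-1}$ has the
required properties.
\end{proof}

We call $v_0\in V$ \emph{separating} if $x\mapsto x\cdot v_0$ is a topological
embedding of $\g$ into $V$.

We shall use the standard description of a Lie group by local data (\cite{Neeb},
Theorem II.2.1). Let $W=W^{-1}\ni1$ be a subset of a group $G$ which carries a
manifold structure. Assume that inversion is smooth on $W$, and that
multiplication and each inner automorphism of $G$ restrict to smooth maps into
$W$ near the identity. Then $G$ has a Lie group structure for which some identity
neighborhood of $W$ is an open submanifold.

\begin{thm}\label{global}{\bf(T7)}
Let $\g$ be an admissible Lie algebra, and let $V$ be an admissible module with a
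separating vector. Then there is a connected regular Lie group
$G\subseteq GL(V)$ with Lie algebra $\g$. It acts smoothly on $V$ and induces the
given action of $\g$. The map
\begin{equation}\label{product}
x\mapsto\lim_{j\to\infty}\exp(\Delta_0x)\exp(\Delta_1x)\cdots\exp(\Delta_jx)
\end{equation}
is a diffeomorphism of a neighborhood of $0$ onto a neighborhood of $1$. Every
admissible module integrates to a smooth representation of the universal cover of
$G$.
\end{thm}

\begin{proof}
We first show that $\pi$ is injective near $0$. Let $v_0$ be separating, and
choose $b$ with $|x|_r\le C|x\cdot v_0|_b$. Put $F(x)=\tau(x)v_0$. By continuity
and homogeneity of the second derivative, there is $m$ such that
$|D^2F(y)(x,x)|_b\le C|x|_m^2$ for all $x$ and all $y$ near $0$. By (\ref{dtau}),
$DF(0)x=-x\cdot v_0$. If $x$ is small and $\tau(x)=\id$, then Taylor's formula
and (\ref{interp}) give
\[
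|x|_r\le C|x\cdot v_0|_b\le C|x|_m^2\le C|x|_r|x|_{2m+3r+2}.
\]
When the last seminorm is small, this forces $|x|_r=0$, and then $x=0$ by
(\ref{interp}). Since $\pi$ is multiplicative, it is injective near $0$.

Choose an open neighborhood $W=W^{-1}$ of $0$ such that the group axioms hold,
and $\pi$ is injective and multiplicative, on all products of at most four
elements of $W$. Let $G$ be generated by $\pi(W)$, and give $\pi(W)$ the manifold
structure of $W$. Conjugation by $\pi(z)$, $z\in W$, is given near the identity
by the smooth map $x\mapsto zxz^{-1}$. Every inner automorphism is a composition
of these. By the result quoted above, $G$ is a Lie group and $\pi$ is a local
isomorphism. We replace $G$ by its identity component. The action on $V$ is
smooth near the identity by Proposition \ref{rep}, hence everywhere.

For $\xi$ near $0$ in $P\g$, the curve $\pi\circ\Gamma(0,\xi)$ starts at $1$, has
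logarithmic derivative $\xi$, and depends smoothly on $\xi$. For general $\xi$
put $\xi^{(k)}(t)=N^{-1}\xi((k+t)/N)$, $0\le k<N$. These curves are near $0$ for
large $N$, locally uniformly in $\xi$. Concatenating the corresponding curves in
$G$ gives a $C^1$ solution of $\delta\gamma=\xi$, which is smooth if $\xi$ is.
Its endpoint $\evol(\xi^{(0)})\cdots\evol(\xi^{(N-1)})$ is smooth in $\xi$. So
$G$ is regular, and $\evol$ is even defined and smooth on $P\g$.

By (\ref{chart}), $\pi(x)=\evol(\dot Sx)$. On $[t_j,t_{j+1}]$ we have
$\dot Sx=\dot\theta_j\Delta_jx$, so during this interval the solution is
multiplied on the right by $\exp(\Delta_jx)$. Thus the map (\ref{product}) is
$\pi$. The last assertion follows from Proposition \ref{rep}, since local
homomorphisms extend to simply connected groups.
\end{proof}

\section{Kac--Moody groups}\label{kacmoody}

\subsection{The algebraic setting}

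Let $A$ be a symmetrizable generalized Cartan matrix of size $\ell$, and let
$\g(A)=\nn_-\oplus\h\oplus\nn_+$ be its complex Kac--Moody algebra. We use the
notation of \cite{Kac}. The Chevalley generators are $e_i,f_i$, the simple roots
and coroots are $\alpha_i,\alpha_i^\vee$, and $\h_\R$ is the real form of $\h$.
The standard invariant form $(\,|\,)$ has $(\alpha_i|\alpha_i)>0$ and induces
$\nu:\h\to\h^*$. The weight $\rho$ satisfies
$2(\rho|\alpha_i)=(\alpha_i|\alpha_i)$.

Let $*$ be the antilinear anti-involution with $e_i^*=f_i$ which fixes $\h_\R$.
The \emph{compact form} is $\kk=\{x\mid x^*=-x\}$. As a real Lie algebra it is
generated by
\[
\mathcal X=\sqrt{-1}\,\h_\R\cup\{e_i-f_i,\ \sqrt{-1}\,(e_i+f_i)\mid1\le i\le\ell\}.
\]
For a dominant integral weight $\Lambda\in\h_\R^*$, let $L(\Lambda)$ be the
irreducible highest weight module. The elements of $\mathcal X$ act on it locally
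finitely. We need the following facts from \cite{Kac}.
\begin{itemize}
\item[(K1)] $[x,y]=(x|y)\nu^{-1}(\alpha)$ for $x\in\g_\alpha$,
$y\in\g_{-\alpha}$ (Theorem 2.2).
\item[(K2)] The Hermitian form $(x|y)_0=(x|y^*)$ is positive definite on
$\nn_-\oplus\nn_+$, and $L(\Lambda)$ carries a positive definite Hermitian form.
For both forms, distinct weight spaces are orthogonal and $x^*$ acts as the
adjoint of $x$ (\S2.7 and Theorem 11.7).
\item[(K3)] Let $(b_s)$ be an orthonormal basis of $\nn_+$ consisting of root
vectors, and let $y_-$ denote the $\nn_-$-component of $y$. For
$z\in\g_{-\alpha}$, $\alpha>0$, and for $v\in L(\Lambda)$ of weight $\lambda$,
\begin{align*}
\sum_s[b_s^*,[b_s,z]_-]&=\big(2(\rho|\alpha)-(\alpha|\alpha)\big)z,\\
2\sum_sb_s^*b_sv&=\big((\Lambda+2\rho|\Lambda)-(\lambda+2\rho|\lambda)\big)v
\end{align*}
(Lemma 11.6 and Corollary 2.6).
\end{itemize}

The form $(\,|\,)_0$ may be indefinite on $\h$. There we replace it by the
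Hermitian extension of any Euclidean product on $\h_\R$. This gives an inner
product $\la\,,\ra$ on $\g(A)$ for which $*$ is isometric.

Let $Y$ be $\g(A)$ or $L(\Lambda)$. We write $Y=\bigoplus_{l\in\Z}Y_l$, where the
degree of a weight $\lambda$ is the height of $\lambda$, resp.\ of
$\lambda-\Lambda$. The spaces $Y_l$ are finite-dimensional and mutually
orthogonal, and $\g_0=\h$. Let $Q$ act on $Y_l$ by $\la l\ra:=1+|l|$. We denote
by $Y^\infty$ the resulting Hilbert scale, with the norms
\[
|v|_n^2=\sum_l\la l\ra^{2n}\|v_l\|^2 .
\]
It is regarded as a real space with the real parts of the inner products. Since
$Q$ commutes with $*$, the closure $\kk^\infty$ of $\kk$ in $\g(A)^\infty$ is a
Hilbert scale too.

\subsection{Estimates}

Bounds of the following type go back to \cite{KP1}. We include the proof.

\begin{lem}\label{linear}
For $x\in\g_j$ and $v\in Y_l$ we have
$\|x\cdot v\|\le C(\la j\ra+\la l\ra)\|x\|\,\|v\|$.
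\end{lem}

\begin{proof}
For $j=0$ this is clear, because the weights of $Y_l$ have size $O(\la l\ra)$.
For the same reason, the scalars in (K3) are $O(\la l\ra^2)$ in degree $l$.
Pairing (K3) with $z\in\g_l$, $l<0$, resp.\ with $v\in L(\Lambda)_l$, we obtain
\[
\sum_s\|[b_s,z]_-\|^2\le C\la l\ra^2\|z\|^2,\qquad
\sum_s\|b_sv\|^2\le C\la l\ra^2\|v\|^2 .
\]
Expand $x\in\nn_+$ in the basis $(b_s)$. The Cauchy--Schwarz inequality gives
\[
\|[x,z]_-\|\le C\la l\ra\|x\|\,\|z\|,\qquad\|xv\|\le C\la l\ra\|x\|\,\|v\| .
\]
For $L(\Lambda)$ this settles the case $j>0$, and taking adjoints settles $j<0$.

For $\g(A)$ it settles the case $j>0$, $j+l<0$. Taking adjoints gives the case
$j,l<0$. Applying $*$ and interchanging the two arguments, we get all cases in
which $j$, $l$ and $j+l$ are non-zero. The case $l=0$ follows from the case
$j=0$. Finally, if $l=-j\ne0$, then by (K1)
\[
[x,v]=\sum_\alpha(x_\alpha|v_{-\alpha})\nu^{-1}(\alpha),
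\]
summed over the roots of height $j$. Its norm is at most $C|j|\,\|x\|\,\|v\|$.
\end{proof}

\begin{prop}\label{KMadm}
$\kk^\infty$ is an admissible Lie algebra, and each $L(\Lambda)^\infty$ is an
admissible $\kk^\infty$-module.
\end{prop}

\begin{proof}
Let $x=\sum x_j\in\kk$ and $v=\sum v_l\in Y$. We have the elementary inequalities
\begin{align*}
\la j+l\ra^n(\la j\ra+\la l\ra)&\le C_n\big(\la j\ra^{n+1}+\la l\ra^{n+1}\big),\\
\big|\la j+l\ra^n-\la l\ra^n\big|(\la j\ra+\la l\ra)
&\le C_n\big(\la j\ra^{n+1}+\la j\ra\la l\ra^n\big),
\end{align*}
as well as $\sum_j\la j\ra^p\|x_j\|\le C|x|_{p+1}$. Lemma \ref{linear} and
Young's inequality for convolutions on $\Z$ therefore give
\begin{align}
|x\cdot v|_n&\le C_n\big(|x|_{n+2}|v|_0+|x|_1|v|_{n+1}\big),\label{km1}\\
\|Q^n(x\cdot v)-x\cdot Q^nv\|&\le C_n\big(|x|_{n+2}|v|_0+|x|_2|v|_n\big).
\label{km2}
\end{align}
By (\ref{km1}), the bracket and the actions extend to the completions and satisfy
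(\ref{tame}).

Put $w=Q^nv$. In $L(\Lambda)$ we have $\operatorname{Re}\la x\cdot w,w\ra=0$. In
$\g(A)$ we have $\operatorname{Re}([x,w]|w)_0=0$, and the two forms differ only
on $\h$. Hence
\[
|\operatorname{Re}\la[x,w],w\ra|\le C\|[x,w]_0\|\,\|w_0\|
\le C\sum_j\la j\ra\|x_j\|\,\|w_{-j}\|\,\|w\|\le C|x|_1\|w\|^2 .
\]
Together with (\ref{km2}), this proves (\ref{en}) with $r=2$ in both cases. The
estimate extends to the completions by continuity, and Proposition \ref{energy}
applies.
\end{proof}

\subsection{The Lie group}

Extend $\alpha_1^\vee,\dots,\alpha_\ell^\vee$ to a basis of $\h_\R$. Let
$(\Lambda_p)$ be the dual basis, and put $V=\bigoplus_pL(\Lambda_p)$. The
operators $e^X$, $X\in\mathcal X$, generate a group $K$ of unitary operators on
$V$. This is the unitary form of the Kac--Moody group, realized on the
fundamental modules and taken with the full torus
$\exp(\sqrt{-1}\,\h_\R)$.

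\begin{thm}\label{KM}
For every symmetrizable generalized Cartan matrix $A$ there is a connected
regular Fr\'echet--Lie group $K^\infty$ with the following properties.
\begin{itemize}
\item[(i)] Its Lie algebra is $\kk^\infty$, and it acts smoothly, faithfully and
unitarily on $V^\infty=\bigoplus_pL(\Lambda_p)^\infty$.
\item[(ii)] It contains $K$ as a dense subgroup.
\item[(iii)] Every $L(\Lambda)^\infty$ integrates to a smooth unitary
representation of its universal cover.
\end{itemize}
\end{thm}

\begin{proof}
Let $v_p\in L(\Lambda_p)$ be a highest weight vector of norm one, and let
$v_0=\sum_pv_p$. For $y\in\g_{-\alpha}$, $\alpha>0$, (K1) and (K2) give
\[
\|yv_p\|^2=\Lambda_p([y^*,y])=(\Lambda_p|\alpha)\|y\|^2 .
\]
Here $\sum_p(\Lambda_p|\alpha)\ge\frac12\min_i(\alpha_i|\alpha_i)>0$, and
different roots give orthogonal vectors. For $y\in\h$ we have
$\|yv_0\|^2=\sum_p|\Lambda_p(y)|^2$. Hence $\|y\|\le C\|yv_0\|$ for all
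$y\in\g_j$, $j\le0$. An element $x\in\kk^\infty$ has $\|x_j\|=\|x_{-j}\|$, so
$|x|_n\le C|x\cdot v_0|_n$ for all $n$. Thus $v_0$ is separating.

By Proposition \ref{KMadm} and Theorem \ref{global} we obtain a connected regular
Lie group $K^\infty\subseteq GL(V^\infty)$ and the representations in (iii). They
are unitary because the solutions of $\dot u+\xi\cdot u=0$ have constant norm and
depend complex linearly on $u(0)$. For $X\in\mathcal X$, uniqueness in
(\ref{cauchy}) shows that $\exp X$ acts on $V$ as $e^X$. Since $V$ is dense in
$V^\infty$, we may identify $K$ with the subgroup generated by $\exp\mathcal X$.

It remains to prove density. Let $T$ be the set of velocities $\dot c(0)$ of
smooth curves $c:\R\to K^\infty$ with values in $K$ and $c(0)=1$. It is a linear
subspace which contains $\mathcal X$ and is invariant under $\Ad(K)$. Its closure
is therefore invariant under $\ad\mathcal X$. Hence the closure contains $\kk$,
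and $T$ is dense in $\kk^\infty$.

Let $X=\dot c(0)\in T$. We check that $c(1/N)^N\to\exp X$ (for general results of
this Trotter type see \cite{Han}). Put $\gamma_N(t)=c(t/N)^N$, $s=t/N$ and
$B_s=\Ad(c(s))^{-1}$. Then
\[
\delta\gamma_N(t)=\frac1N\sum_{k=0}^{N-1}B_s^k\,\delta c(s).
\]
The curve $s\mapsto B_sy$ solves $\dot u+[\delta c,u]=0$. So (\ref{en}) gives
$|B_sy|_n\le e^{C_ns}|y|_n$ for $s\in I$. Thus the powers $B_s^k$ with $k\le N$
and $s\le1/N$ are uniformly bounded for each norm. Moreover,
$\delta c(s)-X=O(s)$, and $B_sX-X=O(s^2)$ because $[X,X]=0$. From
\[
B_s^k\,\delta c(s)-X=B_s^k(\delta c(s)-X)+\sum_{i<k}B_s^i(B_sX-X)
\]
we conclude that $\delta\gamma_N\to X$ in $P\kk^\infty$. As $\evol$ is continuous
on that space, $\gamma_N(1)\to\exp X$.

So the closure $\overline K$ contains $\exp T$, and hence $\exp\kk^\infty$. By
(\ref{product}) it contains a neighborhood of $1$. Since $K^\infty$ is connected,
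$\overline K=K^\infty$.
\end{proof}

\begin{rem}
A simply connected regular Lie group is determined by its Lie algebra
(\cite{Mil}, Corollary 8.2). So the universal cover of $K^\infty$ does not depend
on the regularization. For untwisted affine $A$, $\kk^\infty$ is the usual double
extension of a smooth loop algebra, and we recover the groups of \cite{PS} up to
coverings.
\end{rem}

\begin{rem}
The restriction to the compact form is necessary for this completion. Suppose
that $\dim\g(A)=\infty$, and choose $d\in\h_\R$ with $\alpha_i(d)=1$ for all $i$.
If $\g(A)^\infty$, or its split real form, belonged to a Lie group with an
exponential function, then $\Ad(\exp d)$ would multiply the component of degree
$j$ by $e^j$. This does not preserve rapid decay. We make no claim about other
completions or about non-symmetrizable matrices.
\end{rem}

\section{Lie algebras of vector fields}\label{fields}

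Let $M$ be a compact Riemannian manifold without boundary. A closed subalgebra of
the algebra $\X(M)$ of vector fields need not belong to a group of
diffeomorphisms, as an example of Omori shows (\cite{Mil}, Warning 8.5). For
tame subalgebras we can now show that the evident necessary condition is
sufficient.

We regard $\X(M)$ and $C^\infty(M,\R^N)$ as Hilbert scales, with
$Q=1+\nabla^*\nabla$. On both, $\X(M)$ acts by Lie derivatives $\mathcal L_x$,
and (\ref{tame}) is the usual product estimate. The operator
$\mathcal L_x+\mathcal L_x^*$ has order zero and norm at most $C\|x\|_{C^1}$. The
commutator $[Q^n,\mathcal L_x]v$ is a sum of terms bilinear in $\nabla^ix$ and
$\nabla^kv$, with $i+k\le2n+1$ and $k\le2n$. By interpolation, its $L^2$ norm is
at most
\[
C_n\big(\|x\|_{C^1}|v|_n+\|x\|_{C^{2n+1}}|v|_0\big).
\]
Sobolev's embedding now gives (\ref{en}), so both modules are admissible.

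\begin{thm}
Let $\g\subseteq\X(M)$ be a closed subalgebra which is a tame space in the
induced grading, for instance the image of a tame linear projection. Then the
following are equivalent.
\begin{itemize}
\item[(a)] The flow of every smooth curve $\xi:I\to\g$ maps $\g$ onto itself.
\item[(b)] There is a connected regular Lie group with Lie algebra $\g$ which
acts smoothly and effectively on $M$ from the right, in such a way that each
$x\in\g$ is its own fundamental vector field.
\end{itemize}
\end{thm}

\begin{proof}
(b)$\Rightarrow$(a). If $\delta\gamma=\xi$ and $\gamma(0)=1$, the flow of $\xi$
is the action of $\gamma(t)$. It acts on $\g$ by $\Ad(\gamma(t))^{-1}$.

(a)$\Rightarrow$(b). Let $\phi_t$ be the flow of $\xi$. The solution of
(\ref{cauchy}) in $\X(M)$ is
\[
u(t)=(\phi_t)_*\Big(v+\int_0^t\phi_s^*f(s)\,ds\Big).
\]
For data in $\g$ and smooth $\xi$ it stays in $\g$, by (a). The same holds for
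small continuous $\xi$, since smooth curves are dense in $P\g$ and $u$ depends
continuously on $\xi$. Hence $\g$ is admissible.

Let $v_0:M\to\R^N$ be an embedding. It is a separating vector of the admissible
module $C^\infty(M,\R^N)$, because $x\cdot v_0=dv_0(x)$ and the bundle map $dv_0$
has a smooth left inverse. Let $G$ be the group given by Theorem \ref{global}.
The operator $\pi(x)$ is composition with the time-one flow of $\dot Sx$. So
every $g\in G$ has the form $gv=v\circ\phi_g$ for a unique diffeomorphism
$\phi_g$, and $\phi_{gh}=\phi_h\circ\phi_g$. This right action is effective. The
formula $\phi_g(p)=v_0^{-1}((gv_0)(p))$ shows that it is smooth and has the
required fundamental fields.
\end{proof}

Condition (a) holds automatically when $\g$ consists of all vector fields
preserving a given tensor field, such as a Poisson structure. For these algebras,
tameness of the linear space $\g$ alone yields a regular Lie group of symmetries.
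No ellipticity or constant rank assumption is required.

\end{document}
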